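\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hd}{\dim_{\mathrm{H}}}
\newcommand{\fd}{\dim_{\mathrm{F}}}
\newcommand{\fs}{\dim^\theta_{\mathrm{F}}}
\newcommand{\frd}{\dim_{\mathrm{Fr}}}
\DeclareMathOperator{\tr}{tr}

\title[Sharp restriction for typical self-conformal measures]{Sharp Fourier restriction estimates\\ for typical self-conformal measures}
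\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Theorems of Stein--Tomas type give Fourier restriction estimates for fractal measures, but in general not the true range of exponents. We find the true range, apart from its boundary, for every self-conformal measure on a typical smooth Cantor set in the line. Here typical means both prevalent and Baire generic, in each class $C^s$ with $3\leq s\leq\infty$. The range depends only on the $L^q$-dimensions of the measure. For $r\geq2$ the $L^r\to L^p$ extension estimate holds above, and fails below, the exponent $p=2/\tau(q)$, where $\tau(q)$ is the $L^q$-dimension and $q=(2r-2)/(r-2)$. No measure with the same $L^q$-dimensions can do better. In particular, Hausdorff measure on a typical $C^\infty$ Cantor set $X$ satisfies the $L^2\to L^p$ estimate for all real $p>2/\hd X$. The main new tool is an inequality, proved by complex interpolation in Schatten classes, which reduces a multiscale restriction estimate to a small family of test functions.
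\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The restriction problem for fractal measures}

Let $\mu$ be a compactly supported Borel probability measure on $\R^d$. The restriction problem, in its dual form, is to find all $r$ and $p$ for which the \emph{extension estimate}
\begin{equation}\label{eq:ext}
\|\widehat{f\mu}\|_{L^p(\R^d)}\lesssim\|f\|_{L^r(\mu)}
\end{equation}
holds for every $f\in L^r(\mu)$. As usual $A\lesssim B$ means $A\leq CB$ for a constant $C$, and $A\approx B$ means $A\lesssim B\lesssim A$. We write $r'$ for the conjugate exponent of $r$, and $e(x)=e^{2\pi ix}$.

If $\mu$ is supported on a set $X$, then \eqref{eq:ext} forces $p\geq 2d/\hd X$. For the sphere, Stein's restriction conjecture asserts that this bound is the only obstruction when $r=\infty$. For a fractal there is no curvature to exploit, and one would like to know which natural measures come close to the bound.

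\subsection{Stein--Tomas estimates and measures which do better}

The fractal Stein--Tomas theorem of Mockenhaupt \cite{Moc00}, Mitsis \cite{Mit02} and Bak--Seeger \cite{BS11} gives \eqref{eq:ext} for $r=2$ and $p>2+4(d-\frd\mu)/\fd\mu$, where $\frd$ and $\fd$ are the Frostman and Fourier dimensions. This range cannot be improved for general measures \cite{HL13,FHR25}. Carnovale, Fraser and de Orellana \cite{CFdO26} brought the $L^q$-dimensions $\tau_\mu(q)$ into the problem. They proved that it suffices to have
\begin{equation}\label{eq:CFdO}
p>\frac{2q}{q-1}+\frac{4(d-\tau_\mu(q))}{\fd\mu}
\end{equation}
for some $q>1$, and they gave a version using the Fourier spectrum, which extends \cite{CFdO24}.

Some measures do much better. Chen \cite{Che14}, Chen--Seeger \cite{CS17} and Shmerkin--Suomala \cite{SS16} reached the exponent $2d/\hd X$ in cases where it is an even integer, using convolution powers. {\L}aba and Wang \cite{LW18} obtained all $p>2d/\hd X$, in every dimension, by placing one of Bourgain's $\Lambda(p)$ sets \cite{Bou89} at each step of a Cantor construction. Recently Li gave exact criteria for a class of Moran measures \cite{Li26a} and for Riesz products \cite{Li26b}. In all of these examples each scale of the measure is prescribed separately.

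The Cantor sets which arise in dynamics are much more rigid: finitely many smooth contractions generate all scales. Their Gibbs measures are also the standard examples of multifractal measures. When the contractions are non-linear, such measures have polynomial Fourier decay under various hypotheses; see \cite{Kau80,BD17,SS24,ARW23,BS23,BKS24}. Inserting this decay in \eqref{eq:CFdO} gives some restriction estimate, but the known decay rates are far from optimal. Moreover, for Hausdorff measure on such a set $X\subset\R$, even the best possible decay would only give $p>4/\hd X-2$. To our knowledge the sharp range was not known for any smooth non-linear system.

\subsection{The $L^q$-dimensions and the sharp range}

We show that for a typical smooth system on the line, and for all of its Gibbs measures at once, the range of \eqref{eq:ext} is given by the $L^q$-dimensions alone (Theorem~\ref{thm:main}). Each $q\in[2,\infty]$ governs one value of $r\in[2,\infty]$, and the Fourier dimension plays no part in the answer.

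The difficulty is a shortage of randomness. When $p$ is not an even integer, the standard route to such estimates is that of \cite{Bou89}. It uses one independent random variable per point in order to control a supremum over all functions. At resolution $1/R$ our Cantor set has a power of $R$ many points, whereas the $C^\infty$ perturbation which we use supplies only $R^{o(1)}$ random variables.

We therefore first reduce the number of functions. The best constant at scale $L^M$ is at most about the $M$th power of the best constant at scale $L$, as in \cite{LW18}. We prove that if this bound is nearly attained, then it is nearly attained on a family of about $e^{O(LM)}$ functions, and that this family depends only on the coarse shape of the pieces of the set (Proposition~\ref{prop:test}). A very small smooth perturbation is enough to spoil all of these functions at once. This gives a small gain over the submultiplicative bound, and repeating the gain drives the growth exponent of the best constant to zero.

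Several ingredients come from elsewhere. The matrix factorisation in Section~\ref{sec:test} is the butterfly factorisation of numerical analysis; see \cite{CDY09}. Schatten norms were brought into restriction theory by Frank and Sabin \cite{FS17}. Interpolating a product of many matrices is the method of Sutter, Berta and Tomamichel \cite{SBT17}, and the weights in Lemma~\ref{lma:lewis} are a variant of those of Lewis \cite{Lew78}. Random perturbations of the pieces of a smooth Cantor set were used by Moreira and Yoccoz \cite{MY01} to study intersections. The passage from local to global estimates follows Tao \cite{Tao99}.

\section{Preliminaries}

\subsection{The $L^q$-dimensions and the Fourier spectrum}

Let $\mathcal Q_\delta$ be the grid of half-open cubes of side $\delta$. For $1<q<\infty$ put
\[
\tau_\mu(q)=\liminf_{\delta\to0}\frac{\log\sum_{Q\in\mathcal Q_\delta}\mu(Q)^q}{(q-1)\log\delta},\qquad
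\tau_\mu(\infty)=\frd\mu=\liminf_{\delta\to0}\frac{\log\max_{Q\in\mathcal Q_\delta}\mu(Q)}{\log\delta}.
\]
These numbers are non-increasing in $q$ and are at most the Hausdorff dimension of the support. For $0<\theta\leq1$ the Fourier spectrum $\fs\mu$ is the supremum of those $\beta$ for which $\int|\widehat\mu(\xi)|^{2/\theta}|\xi|^{\beta/\theta-d}\,d\xi<\infty$. It is non-decreasing in $\theta$, and it equals $\tau_\mu(2)$ at $\theta=1$ when the support is Lebesgue null \cite{Fra24}.

\subsection{Self-conformal measures}

Fix $N\geq2$ and $s\in\{3,4,\dots,\infty\}$. Let $\I^s$ be the set of systems $\Phi=(\phi_1,\dots,\phi_N)\in C^s([0,1])^N$ such that $0<|\phi_i'|<1$ and the intervals $\phi_i([0,1])$ are disjoint subsets of $(0,1)$. This is an open set. The attractor $X=\bigcup_i\phi_i(X)$ is a Cantor set of Lebesgue measure zero.

Put $\A=\{1,\dots,N\}$. For a word $u$ over $\A$, let $\phi_u$ be the composition of the corresponding maps, with the first letter outermost, and write
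\[
I_u=\phi_u([0,1]),\qquad \ell_u=|I_u|,\qquad x_u=\phi_u(0),\qquad \psi_u=(\phi_u-x_u)/\ell_u .
\]
For the empty word $\psi_u$ is the identity. We use without comment the standard bounded distortion estimates
\[
|\phi_u'|\approx\ell_u,\qquad|\phi_u''|\lesssim\ell_u,\qquad\ell_{uv}\approx\ell_u\ell_v,\qquad\operatorname{dist}(I_u,X\setminus I_u)\gtrsim\ell_u .
\]
Directly from the definitions,
\begin{equation}\label{eq:rescale}
\psi_u(x_{wv})-\psi_u(x_w)=(\ell_{uw}/\ell_u)\,\psi_{uw}(x_v).
\end{equation}

A probability measure $\mu$ on $X$ is \emph{self-conformal} if $\mu=\sum_i(\phi_i)_*(g_i\mu)$ for some positive H\"older functions $g_i$ on $[0,1]$. This includes the Bernoulli measures, normalised Hausdorff measure, and the equilibrium states of all H\"older potentials. Write $\mu_u=\mu(I_u)$. Iterating the definition gives $\mu|_{I_u}=(\phi_u)_*(g_u\mu)$, where, for some $c,C>0$,
\begin{equation}\label{eq:gibbs}
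g_u\approx\mu_u,\qquad|g_u(x)-g_u(y)|\lesssim\mu_u|x-y|^c,\qquad\mu_{uv}\approx\mu_u\mu_v,\qquad\ell_u^C\lesssim\mu_u\lesssim\ell_u^c .
\end{equation}
In particular $\tau_\mu(\infty)>0$.

\subsection{Typical systems}

A Borel subset of $C^s([0,1])^N$ is \emph{shy} if some compactly supported probability measure gives zero mass to all of its translates. Countable unions of shy sets are shy, and shy sets have empty interior \cite{HSY92}. We say that a \emph{typical} $\Phi\in\I^s$ has a property if the systems without it are contained in a shy $F_\sigma$ subset of $\I^s$. Such a set is also meagre. So the property is both prevalent and Baire generic.

\section{Main results}

For $2\leq r\leq\infty$ put $q(r)=(2r-2)/(r-2)$, with $q(2)=\infty$ and $q(\infty)=2$. For a measure $\mu$ on $\R^d$ define
\[
p_\mu(r)=\begin{cases}
2d/\tau_\mu(q(r)),&2\leq r\leq\infty,\\
dr'/\tau_\mu(\infty),&1<r\leq2.
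\end{cases}
\]

\begin{thm}\label{thm:main}
Let $3\leq s\leq\infty$. A typical $\Phi\in\I^s$ has the following property. For every self-conformal measure $\mu$ of $\Phi$ and every $1<r\leq\infty$, the estimate
\[
\|\widehat{f\mu}\|_{L^p(\R)}\lesssim\|f\|_{L^r(\mu)}
\]
holds if $p>p_\mu(r)$ and fails if $p<p_\mu(r)$.
\end{thm}

The negative half is elementary and applies to all measures. So these measures satisfy the best restriction estimates which their $L^q$-dimensions allow.

\begin{prop}\label{prop:nec}
Let $\mu$ be a compactly supported probability measure on $\R^d$. If \eqref{eq:ext} holds and $1<r\leq\infty$, then $p\geq p_\mu(r)$.
\end{prop}

\begin{proof}
We may assume $p<\infty$. If $Q\in\mathcal Q_\delta$ and $|\xi|\leq c/\delta$, then $|\widehat{1_Q\mu}(\xi)|\geq\mu(Q)/2$. For $r\leq2$, the choice $f=1_Q$ gives $\mu(Q)^{1/r'}\lesssim\delta^{d/p}$, which is the claim. For $r>2$ take $f=\sum_Q\pm\mu(Q)^{1/(r-2)}1_Q$ with random signs, and put $q=q(r)$. Khintchine's inequality gives
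\[
\delta^{-d/p}\Big(\sum_Q\mu(Q)^q\Big)^{1/2}\lesssim\Big(\sum_Q\mu(Q)^q\Big)^{1/r}.
\]
Since $\frac12-\frac1r=\frac1{2(q-1)}$, this implies $\tau_\mu(q)\geq2d/p$.
\end{proof}

Hausdorff measure on $X$ is Ahlfors regular, so all of its $L^q$-dimensions equal $\hd X$. This gives the following special case.

\begin{cor}
For a typical $\Phi\in\I^s$, Hausdorff measure on $X$ satisfies the $L^2\to L^p$ extension estimate for every $p>2/\hd X$. No probability measure on $X$ satisfies \eqref{eq:ext} with $p<2/\hd X$, even for $r=\infty$.
\end{cor}

The case $f=1$ already determines part of the Fourier spectrum.

\begin{cor}
For a typical $\Phi\in\I^s$, every self-conformal measure $\mu$ satisfies $\widehat\mu\in L^p$ for all $p>2/\tau_\mu(2)$. Moreover, $\fs\mu=\tau_\mu(2)$ for all $\theta\in[\tau_\mu(2),1]$.
\end{cor}

\begin{proof}
The first claim is the case $r=\infty$ of Theorem~\ref{thm:main}. It shows that $\fs\mu\geq\theta$ for $\theta<\tau_\mu(2)$. The spectrum is non-decreasing and equals $\tau_\mu(2)$ at $\theta=1$, so the second claim follows.
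\end{proof}

Some systems must be excluded from Theorem~\ref{thm:main}; see Section~\ref{sec:example}. We do not decide the endpoint $p=p_\mu(r)$, and the proof does not identify an explicit system for which the conclusion holds.

\section{Testing a product matrix on few vectors}\label{sec:test}

Fix $2<p<\infty$ and put $\gamma=\frac12-\frac1p$. We identify a vector $\sigma$ with the diagonal matrix that it defines. For a finite matrix $T$ and $1\leq\alpha\leq\infty$ put
\[
\N_\alpha(T)=\max_\sigma\|\sigma^\gamma T\|_{S^{2\alpha}},
\]
where $\sigma$ runs over the probability vectors on the rows of $T$ and $S^{2\alpha}$ is the Schatten class. This is a norm, and it is non-increasing in $\alpha$. By H\"older's inequality $\N_\infty(T)=\|T\|_{\ell^2\to\ell^p}$.

Let $L\geq2$ and $M\geq1$ be integers, put $R=L^M$, and write $[L]=\Z\cap[0,L)$. We expand $\xi\in[R]$ as $\sum_{j=1}^ML^{j-1}\xi_j$ with $\xi_j\in[L]$. Consider a finite rooted tree with levels $V_0,\dots,V_M$, and let $v_j\in V_j$ denote the ancestor of $v\in V_M$. Suppose that each vertex $w\notin V_M$ carries a matrix $K_w$, with rows indexed by $[L]$ and columns by the children of $w$, and a unimodular function $\chi_w$ on $[L]$. Define
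\begin{equation}\label{eq:product}
T(\xi,v)=\chi(\xi,v)\prod_{j=1}^MK_{v_{j-1}}(\xi_j,v_j),\qquad\chi(\xi,v)=\prod_{j=1}^M\chi_{v_{j-1}}(\xi_j).
\end{equation}

\begin{prop}\label{prop:test}
We have $\N_\infty(T)\leq\max_w\N_\infty(K_w)^M$.

Moreover, let $\alpha\geq2$ be an integer with $2\alpha\gamma\geq1$. There are a probability measure $\nu$ on $\R$, depending only on $\alpha$, and families $\mathcal H_b$ $(b\in\R)$ of at most $R4^{LM}$ vectors in the unit ball of $\ell^2(V_M)$, with the following properties. The families depend measurably on $b$ and are determined by the matrices $K_w$ alone. For every choice of the functions $\chi_w$,
\begin{equation}\label{eq:test}
\N_\alpha(T)^{\alpha+2}\leq2^{M+2}R^{1/(2\alpha)}Q^{\alpha+1}\int\max_{\xi'\in[R],\,h\in\mathcal H_b}\big\|T\big(\overline{\chi(\xi',\cdot)}\,h\big)\big\|_{\ell^p}\,d\nu(b),
\end{equation}
where $Q=\big(3\max_w\N_\alpha(K_w)\big)^M$.
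\end{prop}

We first deal with a single matrix. Complex powers of a positive semi-definite matrix are taken to vanish on its kernel.

\begin{lma}\label{lma:lewis}
Let $\alpha$ be as above, let $K$ be a matrix, and let $\sigma$ be a positive vector on its rows with $\sum\sigma\leq2$. There is an entire matrix function $K^\sigma(z)$, bounded on $0\leq\Re z\leq\alpha$, such that $K^\sigma(1)=\sigma^\gamma K$ and, for all real $b$ and all rows $\zeta$,
\[
\|K^\sigma(ib)\|_{\ell^2\to\ell^2}\leq1,\qquad\sum_v|K^\sigma(\alpha+ib)(\zeta,v)|^2\leq3^\alpha\N_\alpha(K)^{2\alpha}\sigma(\zeta).
\]
\end{lma}

\begin{proof}
Choose $\omega$ to maximise $G(\omega)=\tr(K^*\omega^{2\gamma}K)^\alpha$ subject to $\omega\geq\sigma$ and $\sum\omega=3$. Then $G(\omega)\leq3^\alpha\N_\alpha(K)^{2\alpha}$. Put $B=\omega^\gamma K$, and let $d(\zeta)$ be the diagonal entries of $(BB^*)^\alpha$, so that $\sum d=G(\omega)$. We have $\partial G/\partial\omega(\zeta)=2\alpha\gamma\,d(\zeta)/\omega(\zeta)$. By maximality, $d/\omega$ takes its largest value at every $\zeta$ with $\omega(\zeta)>\sigma(\zeta)$. These $\zeta$ have total $\omega$-mass at least $1$, so $d\leq G(\omega)\,\omega$ everywhere.

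Let $B=U|B|$ be the polar decomposition and put $K^\sigma(z)=(\sigma/\omega)^{\gamma z}U|B|^z$. On $\Re z=\alpha$, row $\zeta$ has squared norm $(\sigma/\omega)^{2\alpha\gamma}(\zeta)\,d(\zeta)\leq G(\omega)\sigma(\zeta)$. The other properties are immediate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Let $\sigma$ be a probability vector on $[R]$. Write it as a product of conditional probabilities, $\sigma(\xi)=\prod_j\sigma_{\xi_{>j}}(\xi_j)$, where $\xi_{>j}=(\xi_{j+1},\dots,\xi_M)$. Then $\sigma^\gamma T=B_1B_2\cdots B_M$, where
\[
B_j:\ell^2(V_j\times[L]^{M-j})\to\ell^2(V_{j-1}\times[L]^{M-j+1})
\]
is block diagonal, with one block $\chi_w\sigma_{\xi_{>j}}^\gamma K_w$ for each pair $(w,\xi_{>j})$ with $w\in V_{j-1}$. Indeed, exactly one path of indices joins a column $v$ to a row $\xi$ in this product. Taking operator norms proves the first claim.

Now let $\sigma$ attain $\N_\alpha(T)$, which we may assume is non-zero. Increase each entry of each $\sigma_{\xi_{>j}}$ to the next larger multiple of $1/L$, and keep the same notation. These vectors now have sum at most $2$ and belong to a fixed set of at most $4^L$ vectors. Their product $\sigma$ has sum at most $2^M$. Put $B=\sigma^\gamma T$ and $E=\|B\|_{S^{2\alpha}}\geq\N_\alpha(T)$.

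Let $\B(z)$ be the product obtained by replacing each block with $\chi_wK_w^{\sigma_{\xi_{>j}}}(z)$. Then $\B(1)=B$ and $\|\B(ib)\|\leq1$. Also
\begin{equation}\label{eq:row}
\B(z)(\xi,v)=\chi(\xi,v)\prod_{j=1}^MK_{v_{j-1}}^{\sigma_{\xi_{>j}}}(z)(\xi_j,v_j).
\end{equation}
Sum the squared moduli over $v_M,\dots,v_1$ and then over $\xi_1,\dots,\xi_M$, in that order. Lemma~\ref{lma:lewis} gives $\|\B(\alpha+ib)\|_{S^2}\leq Q^\alpha$.

For fixed $z$, the product in \eqref{eq:row}, as a function of $v$, is determined by $\xi$ and the $M$ vectors $\sigma_{\xi_{>j}}$. Let $\mathcal H_b$ consist of the complex conjugates of all the functions which can arise in this way for $z=\alpha+ib$, normalised when they are non-zero. Let $\Theta_b$ be the maximum in \eqref{eq:test}. If $g$ is the conjugate of a row of $\B(\alpha+ib)$, then
\begin{equation}\label{eq:rowtest}
\|Bg\|_2\leq2^M\|Tg\|_p\leq2^M\Theta_b\|g\|_2 .
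\end{equation}

Write $B=U|B|$ and consider $F(z)=\tr\big(\B(z)|B|^{2\alpha-z}U^*\big)$. This function is analytic and bounded on the strip $0\leq\Re z\leq\alpha$, and $|F(ib)|\leq E^{2\alpha}=F(1)$. Let $\nu$ be the harmonic measure of the strip at the point $1$, conditioned on the line $\Re z=\alpha$. Subharmonicity of $\log|F|$ and Jensen's inequality give
\[
E^{2\alpha}\leq\int|F(\alpha+ib)|\,d\nu(b).
\]
Let $P$ be the spectral projection of $|B|$ onto $[\lambda,\infty)$, where $\lambda=E^2Q^{-1}(4R)^{-1/(2\alpha)}$. For $g$ as above we have $\|Pg\|_2\leq\|Bg\|_2/\lambda$. Also $B$ has rank at most $R$. So Cauchy--Schwarz and \eqref{eq:rowtest} give
\[
|F(\alpha+ib)|\leq\|\B(\alpha+ib)P\|_{S^2}E^\alpha+Q^\alpha\lambda^\alpha R^{1/2}\leq2^M\Theta_b\lambda^{-1}Q^\alpha E^\alpha+\tfrac12E^{2\alpha}.
\]
Integrating and rearranging proves \eqref{eq:test}.
\end{proof}

We will also use the following simple fact. Say that $\Psi(\xi,v)$ is a \emph{multiplier of size} at most $c$ if $\Psi=\sum_na_n(\xi)b_n(v)$ with $\sum_n\|a_n\|_\infty\|b_n\|_\infty\leq c$. Entrywise multiplication by $\Psi$ increases $\N_\alpha$ by a factor of at most $c$. By the exponential series, if $\|a\|_\infty\|b\|_\infty\leq c\lesssim1$, then $e(a(\xi)b(v))-1$ is a multiplier of size $O(c)$.

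\section{A discrete restriction estimate for typical systems}\label{sec:discrete}

\subsection{The statement}

Fix $2<p<\infty$, an integer $m\geq1$, and positive weights $(\pi_v)_{v\in\A^m}$ with sum at most $1$. A \emph{block word} is a word whose length is divisible by $m$. We extend $\pi$ multiplicatively to block words. The weights are \emph{compatible} with $\Phi$ if $\pi_v\leq\min|\phi_v'|^{2/p}$ for all $v\in\A^m$. In that case $\pi_v\leq\ell_v^{2/p}$ for every block word.

A set of block words is \emph{prefix-free} if no member is a prefix of another. The weights of the members of such a set which begin with a block word $w$ add up to at most $\pi_w$. A \emph{cut} is a maximal finite prefix-free set. Let $\Lambda(R)$ be the cut formed by the minimal block words with $\ell_v\leq1/R$. For any word $u$ put
\[
T_u(\Xi,V)=\big(\sqrt{\pi_v}\,e(\xi\psi_u(x_v))\big)_{\xi\in\Xi,\,v\in V},\qquad A_\alpha(R)=\sup_u\N_\alpha\big(T_u([R],\Lambda(R))\big).
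\]
We write $A=A_\infty$ and $\eta(\Phi)=\limsup_{R\to\infty}\log A(R)/\log R$.

\begin{thm}\label{thm:discrete}
The systems $\Phi\in\I^s$ which are compatible with $\pi$ and have $\eta(\Phi)>0$ form a shy $F_\sigma$ set.
\end{thm}

Let $\I(c_0)$ be the set of systems with $c_0\leq|\phi_i'|\leq1-c_0$ and $|\phi_i''|\leq1/c_0$, for which the intervals $I_i$ are at distance at least $c_0$ from each other and from $\{0,1\}$. In this section all systems lie in some $\I(c_0)$, and constants depend only on $N,p,m,\pi$ and $c_0$.

\begin{lma}\label{lma:stable}
Let $R\geq2$. Let $\Xi\subset\R$ have diameter $\lesssim R$ and separation $\gtrsim1$. Let $V$ be a finite prefix-free set with $\ell_v\lesssim1/R$, let $y_v=\psi_u(x_v)+O(1/R)$, and put $T=(\sqrt{\pi_v}\,e(\xi y_v))_{\xi\in\Xi,\,v\in V}$.
\begin{enumerate}
\item If $\lambda\approx1$ and $V'$ is a cut with $\ell_v\approx1/R$, then $\N_\alpha(T)\lesssim\N_\alpha(T_u(\lambda[R],V'))$. In particular $\N_\alpha(T)\lesssim A_\alpha(R)$.
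\item Suppose that $\pi$ is compatible with $\Phi$ and that the points $x_v$ lie in an interval of length $O(\rho)$, where $\rho\leq1$ and $\rho R$ is large. Then $\N_\infty(T)\lesssim A(\rho R)$.
\item Restricting the supremum in $A_\alpha(R)$ to words of length $|u|\leq C_0\log R$ changes it by a bounded factor, if $C_0$ is large enough.
\end{enumerate}
\end{lma}

\begin{proof}
(1) Split $\Xi$ into boundedly many sets, each of which has a translate that can be moved injectively into $\lambda[R]$ by moving each point by $O(1)$. Translation multiplies the columns by phases. Moving the frequencies by $O(1)$, or the points $y_v$ by $O(1/R)$, introduces a multiplier of bounded size. So we may assume that $\Xi\subset\lambda[R]$.

If $v\in V$ has a prefix $w\in V'$, replace $y_v$ by $\psi_u(x_w)$. These columns then form the product of $T_u(\Xi,V')$ with the matrix whose $(w,v)$ entry is $(\pi_v/\pi_w)^{1/2}$ when $w$ is a prefix of $v$, and $0$ otherwise. That matrix is a contraction. Every other $v\in V$ extends to a word in $V'$ by adding boundedly many letters. These extensions are distinct, and they change the weight by a bounded factor and the position by $O(1/R)$.

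(2) The words in $V$ have boundedly many prefixes $w\in\Lambda(1/\rho)$, so we may fix $w$. Apply \eqref{eq:rescale} and split $(\ell_{uw}/\ell_u)\Xi$ into $O(1/\rho)$ sets which are $1$-separated. Part (1) gives the bound $\pi_w^{1/2}\rho^{-1/p}A(\rho R)\lesssim A(\rho R)$.

(3) If $u'$ is a suffix of $u$ with $\ell_{u'}\leq1/R$, then $\psi_u=\pm\psi_{u'}+O(1/R)$. A change of sign only conjugates the matrix.
\end{proof}

\subsection{The product structure}

Let $R=L^M$ and $|u|\leq C_0\log R$. Let $\Phi$ and $\Phi^0$ be two systems with
\begin{equation}\label{eq:close}
\|\Phi-\Phi^0\|_{C^1}\leq R^{-3/4}L^{-1}.
\end{equation}
Objects with a superscript $0$ belong to $\Phi^0$, and $A_\alpha$ always refers to $\Phi$. Consider the tree with levels $V_j=\Lambda^0(L^j)$, and put
\[
y_w=\phi_u(x_w)/\ell_u^0,\qquad y_w^0=\phi_u^0(x_w^0)/\ell_u^0 .
\]
For $w\in V_{j-1}$, a child $w'$ of $w$, and $\zeta\in[L]$, define
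\[
K_w(\zeta,w')=(\pi_{w'}/\pi_w)^{1/2}e\big(L^{j-1}\zeta(y^0_{w'}-y^0_w)\big),\qquad\chi_w(\zeta)=e(L^{j-1}\zeta y_w).
\]
Let $T$ be given by \eqref{eq:product}. Note that the tree and the matrices $K_w$ depend only on $\Phi^0$ and $u$.

\begin{lma}\label{lma:product}
We have $\N_\alpha(K_w)\lesssim A_\alpha(L)$ and $\N_\alpha(T_u([R],\Lambda(R)))\leq C^M\N_\alpha(T)$. Moreover, for each $\xi'\in[R]$ there is a multiplier $\Psi$ of size at most $C^M$, which is unimodular and is determined by $\Phi^0$, $u$ and $\xi'$, such that
\begin{equation}\label{eq:kernel}
T(\xi,v)\overline{\chi(\xi',v)}=\sqrt{\pi_v}\,\Psi(\xi,v)\,e\big((\xi-\xi')y_v\big)\big(1+O(R^{-1/2})\big).
\end{equation}
\end{lma}

\begin{proof}
Put $\epsilon=R^{-3/4}L^{-1}$. For words $w$ of length $O(\log R)$, contraction and the chain rule give $|\phi_w-\phi^0_w|\lesssim\epsilon$ and $\phi_w'/(\phi^0_w)'=\exp(O(\epsilon\log R))$. Hence, if $w\in V_{j-1}$ and $w'$ is any descendant of $w$,
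\begin{equation}\label{eq:incr}
y_{w'}-y_w=y^0_{w'}-y^0_w+O(L^{-j}R^{-3/4}\log R).
\end{equation}
The bound for $K_w$ now follows from \eqref{eq:rescale} and Lemma~\ref{lma:stable}(1).

By \eqref{eq:incr} we have $T(\xi,v)=\sqrt{\pi_v}\,e(\xi y_v)\prod_je(L^{j-1}\xi_j\epsilon_j(v))$, where $\epsilon_j(v)=O(L^{-j})$. The product over $j$ and its reciprocal are multipliers of size at most $C^M$. So the second bound also follows from Lemma~\ref{lma:stable}(1). Finally, \eqref{eq:incr} gives \eqref{eq:kernel} with
\[
\Psi(\xi,v)=\prod_{j=1}^Me\big(L^{j-1}\xi_j(y^0_{v_j}-y^0_v)\big)\,e\big(-L^{j-1}\xi_j'(y^0_{v_{j-1}}-y^0_v)\big).\qedhere
\]
\end{proof}

Take $\Phi^0=\Phi$ and use the first claim of Proposition~\ref{prop:test}. This gives
\begin{equation}\label{eq:submult}
A(L^j)\leq(CA(L))^j\quad(j\geq1),\qquad\text{and hence}\qquad\eta(\Phi)\leq\max\Big\{0,\frac{\log(CA(L))}{\log L}\Big\}.
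\end{equation}

\subsection{A smooth random perturbation}

For $l\geq1$ put $k_l=3+\lceil\log l\rceil$ and $M_l=k_l^3$. Define $L_1=2$ and $L_{l+1}=L_l^{M_l}$. When $l$ is fixed we drop it from the notation and write
\[
R=L^M=L_{l+1},\qquad\rho=L^{-k^2},\qquad\delta=L^{2k}/R .
\]
Since $\log L$ grows at least exponentially in $l$, we have $C^{M^2}(\log R)^C=L^{o(1)}$ for every constant $C$.

Fix a smooth function $\beta$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. Let $t_{l,i}$ be independent copies of a random variable $t\in[-1,1]$ with $|\E e(at)|\lesssim\exp(-|a|^{1/2})$. For example, $t$ may be a small multiple of $\sum_nn^{-3/2}U_n$, where the $U_n$ are independent and uniform on $[-1,1]$. Put
\[
G_l(x)=\delta\sum_{i=0}^{1/\rho}t_{l,i}\,\beta(x/\rho-i),\qquad G=\sum_{l\geq1}G_l .
\]
We have $\|G_l\|_{C^n}\lesssim_nL^{2k+nk^2-k^3}$. So the series converges in $C^\infty([0,1])$, and the law of $G$ has compact support there. Fix any $\Phi^*\in C^s([0,1])^N$ and let $\Phi=\Phi^*+(G,\dots,G)$.

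\begin{prop}\label{prop:step}
Fix $c_0>0$. For all large $l$ the following holds with probability at least $1-1/L$. If $\Phi\in\I(c_0)$ is compatible with $\pi$, and $S=\max\{1,A_M(L)\}$, then
\begin{equation}\label{eq:step}
A_M(R)^{M+2}\leq L\,S^{M(M+2)}\big(S^{-k}+L^{-k}+L^{Ck}S^{-k^2}\big).
\end{equation}
\end{prop}

\begin{proof}
By Fubini's theorem we may fix all the variables except the $t_i=t_{l,i}$. Let $\Phi^0$ be the system obtained by setting all $t_i=0$. We may assume that $\Phi\in\I(c_0)$ for some choice of the $t_i$. For large $l$, every choice then gives a system in $\I(c_0/2)$ which satisfies \eqref{eq:close}. For each of these systems, every point $x_w$ is within $O(\delta)$ of $x^0_w$, and $\delta$ is much smaller than $\rho$.

Fix a word $u$ with $|u|\leq C_0\log R$, a frequency $\xi'\in[R]$, and a non-random vector $h$ in the unit ball of $\ell^2(V_M)$. For $\Gamma\subset V_M$ put
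\[
F_\Gamma(\xi)=\sum_{v\in\Gamma}h(v)\sqrt{\pi_v}\,\Psi(\xi,v)\,e\big((\xi-\xi')y_v\big),\qquad\xi\in[R].
\]
Since $\sum_v|h(v)|\sqrt{\pi_v}\leq1$, it follows from \eqref{eq:kernel} that
\begin{equation}\label{eq:toF}
\big\|T\big(\overline{\chi(\xi',\cdot)}\,h\big)\big\|_p\leq\|F_{V_M}\|_p+O(1).
\end{equation}
We will split $V_M$ into sets on which the random variables act by independent translations.

\smallskip
\emph{Step 1: separating the variables.}
Let $v^{[j]}$ be the word $v$ with its first $j$ letters removed. Put $z_v=x^0_{v^{[1]}}$ and $i(v)=\lfloor z_v/\rho\rfloor$. Choose $n\approx k\log L$ with $(1-c_0/2)^n\leq L^{-3k}$. Let $\mathcal S(v)$ be the set of suffixes of $uv$ of length at least $|v|-n$, other than $v^{[1]}$. Call $v$ \emph{exceptional} if $|x^0_w-z_v|\leq5\rho$ for some $w\in\mathcal S(v)$.

In that case one of the words $w$ and $v^{[1]}$ is obtained from the other by adding a non-empty prefix $a$. Hence $z_v$ lies within $O(\rho)$ of the fixed point of $\phi^0_a$. Either $|a|\leq n$, or $a$ is a suffix of $u$ followed by one letter. So $i(v)$ takes at most $L^{Ck}$ values on the set $\Gamma_0$ of exceptional words.

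For fixed $i$, the points $x_v$ with $i(v)=i$ lie in $N$ intervals of length $O(\rho)$. If $\Phi$ is compatible with $\pi$, then Lemma~\ref{lma:stable}(2) gives
\begin{equation}\label{eq:exc}
\|F_{\Gamma_0}\|_p\leq C^ML^{Ck}A(\rho R).
\end{equation}

Now let $v$ be non-exceptional. Let $E(v)$ be the set of integers within distance $4$ of $x^0_w/\rho$ for some $w\in\mathcal S(v)$. It has $O(\log R)$ elements and does not contain $i(v)$. Thus $\prod_{i\in E(v)}|i-i(v)|$ is a positive integer of size at most $\exp(O(\log^2R))$. By Chebyshev's estimate it is not divisible by some prime $P$ with $10<P\lesssim\log^2R$. Choose such a prime for each $v$.

Classify the non-exceptional words by their first letter, by $P$, and by the residue of $i(v)$ modulo $P$. This gives $O(\log^4R)$ classes, which are determined by $\Phi^0$ and $u$. Each class $\Gamma$ comes with a residue class $J\subset\Z$ such that $i(v)\in J$ and $E(v)\cap J=\emptyset$ for all $v\in\Gamma$.

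\smallskip
\emph{Step 2: the variables act by translations.}
Fix a class $\Gamma$ and let $v\in\Gamma$. A superscript $J$ will refer to the system obtained from $\Phi$ by setting $t_i=0$ for $i\in J$. Since $E(v)\cap J=\emptyset$, the maps of $\Phi$ and $\Phi^J$ agree at $x_w$ for every $w\in\mathcal S(v)$.

Start from $x_{v^{[n]}}=x^J_{v^{[n]}}+O(\delta)$ and apply $n-1$ contractions. This gives $x_{v^{[1]}}=x^J_{v^{[1]}}+O(\delta L^{-3k})$. At the point $x_{v^{[1]}}$ the bump with index $i(v)$ equals $1$, and the other bumps with index in $J$ vanish. Therefore
\[
x_v=x^J_v+\delta t_{i(v)}+O(\delta L^{-3k}).
\]
Next, $\phi_u(x_v)=\phi^J_u(x_v)$, again because $E(v)\cap J=\emptyset$. The words in $\Gamma$ have the same first letter. So on the points $x^J_v$ with $i(v)=i$, the function $(\phi_u^J)'/\ell^0_u$ is within $O(\rho)$ of a number $\kappa_i$, where $|\kappa_i|\approx1$ and $\kappa_i$ depends only on $\Phi^J$. As $\rho\leq L^{-3k}$, Taylor's formula gives
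\begin{equation}\label{eq:rigid}
y_v=y^J_v+\delta\kappa_{i(v)}t_{i(v)}+O(L^{-k}/R),\qquad\text{where }y_v^J=\phi_u^J(x_v^J)/\ell_u^0 .
\end{equation}
For $i\in J$ put
\[
H_i(\xi)=\sum_{v\in\Gamma,\ i(v)=i}h(v)\sqrt{\pi_v}\,\Psi(\xi,v)\,e\big((\xi-\xi')y^J_v\big),\qquad X_i(\xi)=e\big((\xi-\xi')\delta\kappa_it_i\big)H_i(\xi).
\]
Removing the error term in \eqref{eq:rigid} changes each term of $F_\Gamma$ by a factor $1+\Psi'(\xi,v)$, where $\Psi'$ is a multiplier of size $O(L^{-k})$. Also $\|H_i\|_p=\|X_i\|_p$. So, if $\Phi$ is compatible with $\pi$, Lemma~\ref{lma:stable} gives
\begin{equation}\label{eq:pieces}
\Big\|F_\Gamma-\sum_iX_i\Big\|_p\leq C^ML^{-k}A(R),\qquad\Big(\sum_i\|H_i\|_p^2\Big)^{1/2}\leq C^MA(\rho R).
\end{equation}

\smallskip
\emph{Step 3: concentration.}
Let $Y=\{\xi\in[R]:|\xi-\xi'|\geq R/L^k\}$. By Lemma~\ref{lma:stable}(1), the $\ell^p$ norm of $F_\Gamma$ on the complement of $Y$ is at most $C^MA(R/L^k)$.

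Condition on the $t_i$ with $i\notin J$. Then the $H_i$ and $\kappa_i$ are fixed, and the $X_i$ are independent vectors of norm $\|H_i\|_p$. For $\xi\in Y$ we have $|(\xi-\xi')\delta\kappa_i|\gtrsim L^k$, so $|\E X_i(\xi)|\leq R^{-1}|H_i(\xi)|$. Hence $\|\sum_i\E X_i\|_{\ell^p(Y)}\leq1$. Define $Z\geq0$ by
\[
\Big\|\sum_i(X_i-\E X_i)\Big\|_p=Z\Big(\sum_i\|H_i\|_p^2\Big)^{1/2},
\]
with $Z=0$ if all $H_i$ vanish. The space $\ell^p$ has type $2$, so $\E Z\leq C$. McDiarmid's bounded differences inequality \cite{McD89} then gives
\begin{equation}\label{eq:tail}
\mathbb P(Z>C+a)\leq e^{-a^2/2}\qquad(a>0).
\end{equation}
This bound also holds without the conditioning. By \eqref{eq:submult}, $A(L^j)\leq(CS)^j$. Combining this with \eqref{eq:toF}, \eqref{eq:exc} and \eqref{eq:pieces}, we find that if $\Phi$ is compatible with $\pi$ then
\begin{equation}\label{eq:onetest}
\big\|T\big(\overline{\chi(\xi',\cdot)}\,h\big)\big\|_p\leq C^M(\log R)^4\,S^M\Big(S^{-k}+L^{-k}+\big(L^{Ck}+\max_\Gamma Z\big)S^{-k^2}\Big).
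\end{equation}

\smallskip
\emph{Step 4: all test vectors.}
For each $u$ apply Proposition~\ref{prop:test} with $\alpha=M$. The families $\mathcal H_b$ depend only on $\Phi^0$ and $u$, so they are not random. Let $Z_b$ be the maximum of $Z$ over all $u$, $\xi'$, $\Gamma$ and $h\in\mathcal H_b$. There are at most $R^C4^{LM}$ choices, so \eqref{eq:tail} gives $\E Z_b\lesssim(LM)^{1/2}$. Thus $\E Z_b\leq L$ for large $l$. By Markov's inequality, $\int Z_b\,d\nu(b)\leq L^2$ with probability at least $1-1/L$.

On this event insert \eqref{eq:onetest} into \eqref{eq:test}. By Lemma~\ref{lma:product} we have $Q\leq(CS)^M$, and by Lemmas \ref{lma:stable}(3) and \ref{lma:product} we have $A_M(R)\leq C^M\max_u\N_M(T)$. Since $R^{1/(2M)}=L^{1/2}$ and $C^{M^2}(\log R)^4\leq L^{1/2}$ for large $l$, we obtain \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
We first check that $\{\eta<\epsilon\}$ is open for each $\epsilon>0$. If $\eta(\Phi)<\epsilon$, then there is $L$ for which $A(L)L^{-\epsilon}$ is as small as we like. By Lemma~\ref{lma:stable}(1) and (3), the value of $A(L)$ for any system close enough to $\Phi$ exceeds that for $\Phi$ by at most a bounded factor, which does not depend on $L$. So \eqref{eq:submult} gives $\eta<\epsilon$ near $\Phi$. Compatibility is a closed condition. Hence the set in the theorem is $F_\sigma$.

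Now let $\Phi=\Phi^*+(G,\dots,G)$, where $\Phi^*$ is arbitrary. By the Borel--Cantelli lemma, almost surely the implication in Proposition~\ref{prop:step} holds for every rational $c_0$ and all large $l$. Suppose that for such an outcome $\Phi\in\I^s$ is compatible with $\pi$ and $\eta(\Phi)>0$. Put $a_l=\log A_{M_l}(L_l)/\log L_l$. By \eqref{eq:submult}, $a_l\geq\eta(\Phi)/2$ for large $l$.

Since $k_l\to\infty$, the bracket in \eqref{eq:step} is eventually at most $L^{-2}$. As $A_\alpha$ is non-increasing in $\alpha$, we get
\[
a_{l+1}\leq a_l-\frac1{M_l(M_l+2)}
\]
for all large $l$. But $M_l=O(\log^3l)$, so $a_l\to-\infty$, which is a contradiction. Thus the law of $(G,\dots,G)$ gives zero mass to every translate of the set in the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We impose two conditions on $\Phi$. The first is that $\eta(\Phi)\leq0$ for all $m$, all rational $p>2$ and all compatible rational weights $\pi$. A typical system satisfies this by Theorem~\ref{thm:discrete}.

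The second is a non-linearity condition. Put $D_u=\phi_u''/\phi_u'$, so that
\begin{equation}\label{eq:cocycle}
D_{uv}=D_v+(D_u\circ\phi_v)\,\phi_v' .
\end{equation}
Since $s\geq3$, the functions $D_u$ are uniformly bounded and uniformly Lipschitz. Writing $1^n$ for the word of $n$ ones, $D_{1^n}$ converges uniformly to a function $D_\infty$ which depends only on $\phi_1$. Let $z$ be the fixed point of $\phi_1$. We require that
\begin{equation}\label{eq:nonlinear}
D_\infty(z)\neq\phi_2''(z)/\phi_2'(z)+D_\infty(\phi_2(z))\,\phi_2'(z).
\end{equation}
This is an open condition. Given $\phi_1$, $\phi_2(z)$ and $\phi_2'(z)$, it fails for just one value of $\phi_2''(z)$. Adding to $\phi_2$ a quadratic polynomial with coefficients uniform in $[-1,1]^3$ therefore shows that it fails only on a shy set.

From now on $\Phi$ satisfies both conditions, and $\mu$ is a self-conformal measure. Constants may depend on $\Phi$ and $\mu$.

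\subsection{Local estimates}

\begin{lma}\label{lma:local}
Let $2\leq r\leq\infty$, $q=q(r)$, $p_\mu(r)<p<\infty$ and $\epsilon>0$. For each $R\geq2$ there are a cut $\Lambda$ with $\ell_v\approx_\epsilon1/R$, and a positive function $w$ on $X$ which is constant on each $I_v$, $v\in\Lambda$, with the following properties. We have
\[
\|w\|_{L^{q-1}(\mu)}\lesssim_\epsilon R^\epsilon,\qquad w^{-1}\lesssim_\epsilon R^C,
\]
where $C$ does not depend on $\epsilon$. For every word $u$ and every $1$-separated set $\Xi$ of diameter at most $2R$,
\begin{equation}\label{eq:local}
\Big(\sum_{\xi\in\Xi}\Big|\int f(x)\,e(-\xi\psi_u(x))\,d\mu(x)\Big|^p\Big)^{1/p}\lesssim_\epsilon R^\epsilon\|f\|_{L^2(w\mu)} .
\end{equation}
\end{lma}

\begin{proof}
By decreasing $p$ we may assume that it is rational. Note that $p>2$. For a large $m$, choose compatible rational weights with $\pi_v\approx\min\{\mu_v,\ell_v^{2/p}\}$ on $\A^m$, where the constants do not depend on $m$. Put $\Lambda=\Lambda(R)$ and $w=\mu_v/\pi_v$ on $I_v$. The bound for $w^{-1}$ follows from \eqref{eq:gibbs}.

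Suppose first that $q<\infty$, and choose $a$ with $2/p<a<\tau_\mu(q)$. The sum of $\mu_v^q$ over those $v\in\A^m$ with $\ell_v\approx2^{-j}$ is $O(2^{-j(q-1)a})$. Hence
\[
\sum_{v\in\A^m}\mu_v^q\pi_v^{1-q}\lesssim1+\sum_{v\in\A^m}\mu_v^q\ell_v^{-2(q-1)/p}\lesssim1
\]
uniformly in $m$. If $q=\infty$, we have instead $\mu_v\lesssim\pi_v$ on $\A^m$, again uniformly in $m$. A word in $\Lambda$ consists of at most $1+Cm^{-1}\log R$ blocks. By \eqref{eq:gibbs}, each block costs a factor which is bounded independently of $m$. So $\|w\|_{q-1}\lesssim R^{C/m}$, and we fix $m>C/\epsilon$.

After modulating $f$ we may assume $\Xi\subset[-R,R]$. On each $I_v$ expand $e(-\xi(\psi_u(x)-\psi_u(x_v)))$ in a power series. This reduces \eqref{eq:local} to the same bound for sums $\sum_vc_ve(-\xi\psi_u(x_v))$ with $|c_v|\leq\int_{I_v}|f|\,d\mu$. By Cauchy--Schwarz, $\sum_v|c_v|^2/\pi_v\leq\int|f|^2w\,d\mu$. The bound now follows from Lemma~\ref{lma:stable}(1) and $\eta(\Phi)\leq0$.
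\end{proof}

\subsection{Fourier decay}

We need some polynomial decay, and any exponent will do. Results of this kind are known in several forms \cite{SS24,ARW23,BS23,BKS24}. We include a short proof which covers all H\"older weights. It follows the scheme of \cite{BKS24}, with Lemma~\ref{lma:local} in place of the flattening theorem used there.

\begin{lma}\label{lma:decay}
There is $c>0$ such that $|\widehat\mu(\xi)|\lesssim|\xi|^{-c}$.
\end{lma}

\begin{proof}
Let $P_n$ be the probability on $\A^n$ with weights $\mu_w$. For $w,w'\in\A^n$ put $\Delta=\log|\phi_w'|-\log|\phi_{w'}'|$. We first show that, for each constant $C$,
\begin{equation}\label{eq:nonconc}
(P_n\times P_n\times\mu)\big\{(w,w',y):|\Delta(y)|\leq Ce^{-n}\big\}\lesssim e^{-cn}.
\end{equation}

Consider the words $u=1^i1^j$ and $u'=1^{i-1}21^j$. By \eqref{eq:cocycle} and \eqref{eq:nonlinear}, if $j$ is large and fixed, then $|D_u-D_{u'}|$ is bounded below on $[0,1]$, uniformly for large $i$. Fix $i$ large enough. Then \eqref{eq:cocycle} gives
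\[
|D_{w_1uv}(y)-D_{w_2u'v}(y)|\gtrsim|\phi_v'(y)|
\]
for all words $w_1,w_2,v$ and all $y$.

Fix $y$ and an interval $E$ of length $2e^{-n/3}$. Reveal a random $w\in\A^n$ from the right, $|u|$ letters at a time. Suppose that the suffix $v$ has been revealed and that $|v|\leq cn$. Then at least one of the two continuations $uv$ and $u'v$ rules out $D_w(y)\in E$. By \eqref{eq:gibbs}, each of them has conditional probability $\gtrsim1$. So $P_n(D_w(y)\in E)\lesssim e^{-cn}$. Since $\Delta'=D_w-D_{w'}$, the event $|\Delta'(y)|\leq e^{-n/3}$ has probability $O(e^{-cn})$.

Now fix $w$ and $w'$, and cover $X$ by disjoint intervals $I_v$ whose lengths are comparable to a small multiple of $e^{-n/3}$. The function $\Delta'$ is uniformly Lipschitz. So in each $I_v$, the points with $|\Delta'|>e^{-n/3}$ and $|\Delta|\leq Ce^{-n}$ lie in an interval of length $O(e^{-2n/3})$. By \eqref{eq:gibbs} this interval carries a proportion $O(e^{-cn})$ of $\mu_v$. This proves \eqref{eq:nonconc}.

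Choose $B\geq1$ with $|\phi_i'|\geq e^{1-B}$ for all $i$. Given a large $|\xi|$, put $n=\lfloor\log|\xi|/(3B)\rfloor$ and cover $X$ by disjoint intervals $I_v$ with $\ell_v\approx e^{Bn}/|\xi|$. Then $|\xi|\ell_v^2\lesssim e^{-n}$. We have
\[
\widehat\mu(\xi)=\sum_{w\in\A^n}\sum_v\int_{I_v}g_w(x)\,e(-\xi\phi_w(x))\,d\mu(x).
\]
On $I_v$, replace $g_w$ by its value at a point $y\in I_v$ and $\phi_w$ by its tangent at $y$. Averaging over $y$ gives
\[
|\widehat\mu(\xi)|\lesssim e^{-cn}+\sum_v\int_{I_v}\sum_w\mu_w\big|\widehat{\nu_v}(\xi\ell_v\phi_w'(y))\big|\,d\mu(y),\qquad\nu_v=(\psi_v)_*(g_v\mu)/\mu_v .
\]
The argument of $\widehat{\nu_v}$ has modulus between $ce^n$ and $Ce^{Bn}$. Apply Lemma~\ref{lma:local} with $r=2$, some fixed $p$, and the bounded function $f=g_v/\mu_v$. It shows that, in this range, $|\widehat{\nu_v}|\leq e^{-\epsilon n}$ outside $O_\epsilon(e^{2p\epsilon n})$ unit intervals.

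If the arguments for $w$ and $w'$ lie in the same unit interval, then $|\Delta(y)|\lesssim e^{-n}$. By Cauchy--Schwarz and \eqref{eq:nonconc}, the exceptional intervals therefore contribute $O_\epsilon(e^{p\epsilon n-cn/2})$. Taking $\epsilon$ small completes the proof.
\end{proof}

\subsection{From local to global estimates}

Let $2\leq r\leq\infty$, $p_\mu(r)<p<\infty$ and $\|f\|_{L^r(\mu)}=1$. Put $F=\widehat{f\mu}$. The exponent $q-1$ is conjugate to $r/2$, so the weights in Lemma~\ref{lma:local} satisfy $\|f\|_{L^2(w\mu)}\lesssim_\epsilon R^\epsilon$.

For $v\in\Lambda$, the measure $\mu|_{I_v}$ is $\mu$ multiplied by a smooth bump at scale $1/R$. So by Lemma~\ref{lma:decay}, its Fourier transform is $O_\epsilon(|\xi|^{-c})$ for $|\xi|\geq R^2$. Hence there is $B\geq3$, independent of $\epsilon$, such that
\begin{equation}\label{eq:far}
\big|\widehat{w^{-1}\mu}(\xi)\big|\lesssim_\epsilon R^{-2}\qquad\text{for }|\xi|\geq R^B/2 .
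\end{equation}

Let $W$ be a $1$-separated set of $n$ points on which $|F|>\lambda$. Fix a large integer $K$ and put $R_i=(n+2)^{B^i}$. For each $\xi\in W$ there is $i<K$ such that $W$ has at most $n^{1/K}$ times as many points within distance $R_{i+1}$ of $\xi$ as it has within distance $R_i$. One value of $i$ works for at least $n/K$ points. Take a maximal $R_{i+1}$-separated subset $\{\xi_j\}$ of these points, and put $R=R_i$ and $W_j=W\cap[\xi_j-R,\xi_j+R]$. The sets $W_j$ are at mutual distance at least $R^B/2$, and
\[
n':=\sum_j\#W_j\geq n^{1-1/K}/K .
\]

Put $U_j(x)=\sum_{\xi\in W_j}c_\xi e(-\xi x)$, where $|c_\xi|=1$ and $c_\xi F(\xi)=|F(\xi)|$. The dual form of \eqref{eq:local}, with $u$ the empty word, gives $\|U_j\|_{L^2(w^{-1}\mu)}\lesssim_\epsilon R^\epsilon(\#W_j)^{1/p'}$. By \eqref{eq:far}, the inner products of distinct $U_j$ in $L^2(w^{-1}\mu)$ have total size $O_\epsilon(1)$. Since $p'<2$, we obtain
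\[
\lambda n'\leq\int f\sum_jU_j\,d\mu\leq\|f\|_{L^2(w\mu)}\Big\|\sum_jU_j\Big\|_{L^2(w^{-1}\mu)}\lesssim_\epsilon R^{2\epsilon}(n')^{1/p'} .
\]
Thus $\lambda\lesssim_{K,\epsilon}n^{2\epsilon B^K-(1-1/K)/p}$.

Choose $K$ large and then $\epsilon$ small. For any $p_1>p$ we get $n\lesssim\lambda^{-p_1}$, and therefore $|\{|F|>\lambda\}|\lesssim\lambda^{-p_1}$. As $|F|\leq1$, it follows that $\|F\|_{p_2}\lesssim1$ for all $p_2>p_1$. This proves the positive part of Theorem~\ref{thm:main} for $r\geq2$. For $1<r<2$, interpolate the case $r=2$ with the trivial $L^1\to L^\infty$ bound. The negative part is Proposition~\ref{prop:nec}.\qed

\section{Perturbations of the middle third Cantor set}\label{sec:example}

The maps $x/3+1/12$ and $x/3+7/12$ form a system in $\I^\infty$ whose attractor is a scaled middle third Cantor set. Let $\mu$ be its Bernoulli measure with weights $(1/3,2/3)$. Then $\widehat\mu$ does not tend to zero, so \eqref{eq:ext} fails for every finite $p$. This shows that the exceptional set in Theorem~\ref{thm:main} is not empty.

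Now keep the weights and pass to a typical nearby $C^\infty$ system. As the perturbation tends to zero, the $L^q$-dimensions tend to
\[
\tau(q)=\frac{\log(3^q/(1+2^q))}{(q-1)\log3}.
\]
By Theorem~\ref{thm:main}, the critical exponents for $r=2$, $r=4$ and $r=\infty$ tend to
\[
2/\tau(\infty)\approx5.42,\qquad2/\tau(3)=4,\qquad2/\tau(2)\approx3.74,
\]
respectively.

For comparison, suppose that the Fourier dimension took its largest possible value $\tau(2)$, which is not known. For $r=2$, the Stein--Tomas theorem would then give about $p>6.72$, and \eqref{eq:CFdO} would give about $p>6.58$, with the best choice of $q$ near $5$.

\end{document}
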